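\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Wh}{\operatorname{Wh}^{\operatorname{Top}}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Inj}{\operatorname{Inj}}
\newcommand{\tr}{\operatorname{tr}}

\title{On the Whitehead spectrum of the circle\\ and moduli spaces of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By work of Kupers and of Bustamante, Krannich, and Kupers, the moduli space of a closed smooth manifold of even dimension at least six with finite fundamental group has finitely generated homology groups. We prove that finite generation fails for every compact manifold of dimension at least seven that has a finite covering with positive first Betti number. For all large primes $p$, the smooth and the topological moduli space have infinite dimensional mod $p$ homology in some degree below $2p^2$. This homology comes from the topological Whitehead spectrum of the circle. We realize classes with trace $\alpha_1\beta_1$ by bundles of solid tori, without regard to the concordance stable range, and we detect them by new characteristic classes. The latter exist because the higher Euler characteristics of a family of modules with few cells have high Adams filtration.
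\end{abstract}

\section*{Introduction}

Let $M$ be a compact connected manifold of dimension $d$. Bundles with fiber $M$ are classified by the moduli space $B\Homeo(M)$, or by $B\Diff(M)$ in the smooth case. A subscript $\partial$ will indicate that the boundary is fixed pointwise. A space is of finite type if it is weakly equivalent to a CW-complex with finite skeleta. Extending a theorem of Kupers~\cite{kupers}, Bustamante, Krannich, and Kupers~\cite[Thm.~A]{bkk} proved that $B\Diff(M)$ is of finite type if $M$ is closed, $d\geqslant 6$ is even, and $\pi_1(M)$ is finite.

For infinite fundamental groups, the classical counterexamples are high-dimensional tori~\cite{hatcher,hsiangsharpe} and negatively curved manifolds~\cite{farrelljones}, whose mapping class groups are not finitely generated. The cause is the topological Whitehead spectrum of the circle, which is the cofiber in the sequence
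$$S^1_+\wedge K(\Sp)\to K(\Sp[t^{\pm1}])\to \Wh(S^1).$$
Hesselholt~\cite{hesselholt} determined its homotopy groups in degrees $q\leqslant 3$, and Grunewald, Klein, and Macko~\cite{gkm} did so at an odd prime $p$ for $q\leqslant 4p-7$. The non-zero ones are infinitely generated.

Every loop in $M$ induces a map $\Wh(S^1)\to\Wh(M)$. It does not follow that the moduli space is affected, since Whitehead torsion may be cancelled by self-homotopy equivalences of $M$. Such cancellation does occur. For
$$X_g=(S^1\times D^{2m-1})\,\#\,g(S^m\times S^m)\qquad(m\geqslant 3),$$
the homology of $B\Diff_\partial(X_g)$ is finitely generated in a range of degrees that tends to infinity with $g$, by theorems of Galatius and Randal-Williams~\cite{grw} and Friedrich~\cite{friedrich}; compare~\cite{brw}. Our main result shows that the cancellation is never complete.

\begin{theorem}\label{main}
Let $M$ be a compact connected topological manifold of dimension $d\geqslant 7$ that has a finite covering with positive first Betti number. Then, for every sufficiently large prime number $p$, there is an integer $q<2p^2$ with
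$$\dim_{\F_p}H_q(B\Homeo(M);\F_p)=\infty.$$
The same statement holds for $B\Homeo_\partial(M)$ and, if $M$ is smooth, for $B\Diff(M)$ and $B\Diff_\partial(M)$. In particular, none of these spaces is of finite type.
\end{theorem}

There is no hypothesis on the higher homotopy groups, the tangent bundle, or the mapping class group of $M$. If $M$ itself is orientable, has positive first Betti number, and has the homotopy type of a complex with $r$ cells, then every prime $p\geqslant 8r+5$ will do. For $M$ closed, the theorem also holds for the homology of the discrete group $\Homeo(M)$, by the theorem of Mather and Thurston~\cite{mcduff}.

An infinite finitely generated solvable group has a subgroup of finite index that maps onto $\Z$. So does an infinite fundamental group of a compact $3$-manifold, the last case being due to Agol~\cite{agol}. Hence, Thm.~\ref{main} and~\cite[Thm.~A]{bkk} give the following.

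\begin{corollary}
Let $M$ be a closed connected smooth manifold of even dimension $d\geqslant 8$ whose fundamental group is virtually solvable or is that of a compact $3$-manifold. Then $B\Diff(M)$ is of finite type if and only if $\pi_1(M)$ is finite.
\end{corollary}

The earlier results known to us concern special manifolds. In addition to those mentioned above, infinitely generated homotopy groups were found for solid tori by Budney and Gabai~\cite{budneygabai} and by Bustamante and Randal-Williams~\cite{brw}, and for solid tori and certain products with a circle by Lobo Fernandes and Mu\~noz-Ech\'aniz~\cite{lfme}. To our knowledge, Thm.~\ref{main} is new already for $X_g$ with $g$ large. We do not determine the degree $q$, and we leave open both the dimensions $4\leqslant d\leqslant 6$ and the infinite groups all of whose subgroups of finite index have finite abelianization.

The proof runs as follows. The Euler characteristic of a perfect module over a commutative ring spectrum $R$ is invariant under an action by the circle group $\T$. After localization at $p$, this gives maps
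$$\chi_s\colon K(R)\to\Sigma^{-2s}R\qquad(0\leqslant s\leqslant p-2),$$
which we define in Sect.~\ref{eulersection}. We apply them to the family of $\Sp[G]$-modules given by a fiberwise $G$-covering of a manifold bundle, where $G$ is a finite abelian group. The coefficients of $\chi_s$ at the non-trivial elements of $G$ then vanish for two different reasons. The first is the index theorem of Dwyer, Weiss, and Williams~\cite{dww}. The second, which we prove in Sect.~\ref{vanishingsection}, is that for a family of modules with at most $r$ cells and $1\leqslant s\leqslant p-2-4r$, the mod $p$ reduction of $\chi_s$ vanishes modulo Adams filtration $4$. The difference between the two null-homotopies is a characteristic class. Higher torsion invariants arise in the same manner~\cite{bismutlott,dww}, but our second null-homotopy requires no acyclicity and no condition on the monodromy.

It remains to find bundles on which these classes are non-zero. In Sect.~\ref{matrixsection}, we construct an element of $K_*(\Sp[t^{\pm1}])$ on which $\chi_s$ is a non-zero multiple of $\alpha_1\beta_1t^p$, a class of Adams filtration $3$. Its degree is close to $2p^2$, so the stable parametrized $h$-cobordism theorem does not realize it in a given dimension. After recalling parametrized torsion in Sect.~\ref{torsionsection}, we therefore construct the required bundle of solid tori directly in Sect.~\ref{bundlesection}. In Sect.~\ref{finalsection}, we insert this bundle along loops in $M$ and prove Thm.~\ref{main}.

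\section{The classes $\chi_s$}\label{eulersection}

Throughout, $p\geqslant 5$ is a prime number and $C_p\subset\T$ is the subgroup of order $p$. We work in the $\infty$-category of spectra, and an action by a group means a functor from its classifying space. Stable homotopy groups and the targets of trace maps are implicitly localized at $p$.

We use the following facts; see~\cite[Sect.~4.4]{ravenel}. For $0<m<2p^2$, the group $\pi_m(\Sp)$ is zero unless $m\equiv-1$ modulo $2p-2$, or $m=2p^2-2p-2$, or $m=2p^2-5$. The groups in degrees $2p-3$, $2p^2-2p-2$, and $2p^2-5$ have order $p$ and are generated by $\alpha_1$, $\beta_1$, and $\alpha_1\beta_1$. The class $\alpha_1$ is detected by the operation $P^1$ and desuspends to $\pi_{2p}(S^3)$, and $\alpha_1\beta_1$ is detected by $h_0b_0$ in Adams filtration $3$. In particular, the Hurewicz map of an $m$-connective spectrum is an isomorphism in degrees less than $m+2p-3$. Hence, for $0\leqslant s\leqslant p-2$, there is a unique stable class $\iota_s\colon S^{2s}\to B\T_+$ with Hurewicz image $[\C P^s]$. It factors through $\C P^s_+$.

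Let $T(R)$ be the topological Hochschild spectrum of the ring spectrum $R$. The Dennis trace lifts to a natural map $K(R)\to T(R)^{h\T}$; see~\cite{bhm}. If $R$ is commutative, then multiplication defines a $\T$-invariant map $T(R)\to R$, and we define $\chi$ and $\chi_s$ by
$$\chi\colon K(R)\to T(R)^{h\T}\to F(B\T_+,R),\qquad \chi_s=\iota_s^*\circ\chi\colon K(R)\to\Sigma^{-2s}R.$$

More generally, let $R$ be a family of commutative ring spectra over a space $B$, and let $\Gamma(B,R)$ be its spectrum of sections. A family $P$ of perfect $R$-modules gives a map $\chi(P)\colon B\T_+\to\Gamma(B,R)$ and a class $\chi_s(P)\in\pi_{2s}\Gamma(B,R)$. The power $P^{\otimes p}$, formed over $R$, is a dualizable family of modules over $B\times BC_p$. A generator $\sigma$ of $C_p$ acts on it by an automorphism, and the powers of this automorphism have traces
$$\tr(\sigma^a)\colon BC_{p+}\to\Gamma(B,R).$$
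The next lemma is a form of the known relation between the Fuller trace and topological Hochschild homology~\cite{malkiewichponto}.

\begin{lemma}\label{fuller}
For a suitable generator $\sigma$ and all $a\in\F_p^*$, the map $\tr(\sigma^a)$ is homotopic to the composition of the automorphism $a^{-1}$ of $BC_{p+}$, the canonical map to $B\T_+$, and $\chi(P)$.
\end{lemma}

\begin{proof}
Conjugation in the normalizer of $C_p\subset\Sigma_p$ reduces us to the case $a=1$. The following argument is natural in $(R,P)$, and therefore applies to families.

Let $\mathcal{P}$ be the category of perfect $R$-modules. Edgewise subdivision identifies the $C_p$-spectrum $T(\mathcal{P})$ with the cyclic bar-construction of $\mathcal{P}^{\wedge p}$ twisted by a cyclic permutation $\sigma$, where $C_p$ acts by permuting the factors. The functor $\otimes\colon\mathcal{P}^{\wedge p}\to\mathcal{P}$ is $C_p$-invariant, so it induces a $C_p$-invariant map from the twisted construction to $T(\mathcal{P})\simeq T(R)$, and further to $R$. On the full subcategory on the object $R$, this is the multiplication map on the subdivision of $T(R)$. By Morita invariance, it is therefore the restriction to $C_p$ of the map that defines $\chi$. The Dennis trace of $P$ is given by the invariant vertex $\operatorname{id}_P^{\wedge p}$ of the subdivision, and the image of this vertex is the trace of the $C_p$-equivariant endomorphism $\sigma$ of $P^{\otimes p}$.
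\end{proof}

\section{Families of modules with few cells}\label{vanishingsection}

Let $I$ be the fiber of the unit map $\Sp\to\F_p$, and let
$$J=\Sp/p\wedge\operatorname{cofiber}(I^{\wedge4}\to\Sp).$$
The homotopy groups of $J$ are $\F_p$-vector spaces.

\begin{lemma}\label{survives}
The image of $\alpha_1\beta_1$ in $\pi_{2p^2-5}(J)$ is non-zero.
\end{lemma}

\begin{proof}
It suffices to show that the image of $h_0b_0$ is non-zero in the $E_\infty$-term of the Adams spectral sequence of $\Sp/p$. The May spectral sequence shows that, in filtration $f$, the $E_2$-term for $\Sp$ is concentrated in stems congruent to $-f,\dots,0$ modulo $2p-2$. For $\Sp/p$, the possible residues are therefore $-f,\dots,1$. Since $2p^2-5\equiv-3$, the class $h_0b_0$ is not divisible by $a_0$, so its image in the $E_2$-term for $\Sp/p$ is non-zero. A differential that hits it would originate in filtration at most $1$ and in a stem congruent to $-2$, where the $E_2$-term is zero.
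\end{proof}

Let $\mathcal{C}$ be a presentably symmetric monoidal $\F_p$-linear stable $\infty$-category with unit $\mathbf{1}$, and let $y\in H^2(C_p;\F_p)$ be the Euler class of the standard representation $\C$. For every object $Z$ of $\mathcal{C}$ with a $C_p$-action, there is a natural equivariant map
$$c=y\cdot(\sigma-1)\colon Z\to\Sigma^2Z.$$

\begin{lemma}\label{fatwedge}
Let $\mathbf{1}\to P\to P'$ be a cofiber sequence in $\mathcal{C}$. Then $c$ is zero on the fiber $F$ of the map $P^{\otimes p}\to P'^{\,\otimes p}$.
\end{lemma}

\begin{proof}
The map $\mathbf{1}\to P$ makes $S\mapsto P^{\otimes S}$ a functor on the category of finite sets and injections, and $F$ is the colimit of this functor over the proper subsets of $[p]=\{1,\dots,p\}$. The functor extends to a colimit preserving $\F_p$-linear functor on presheaves of complexes of $\F_p$-vector spaces. Hence, it suffices to treat the corresponding colimit of representable presheaves. This is the presheaf of $\F_p[\Sigma_p]$-modules
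$$F(U)=\begin{cases}\F_p[\Inj(U,[p])]&(|U|<p)\\ 0&(|U|\geqslant p).\end{cases}$$

The irreducible representation $V_\lambda$ of $\Sigma_p$ has defect zero unless the partition $\lambda$ is a hook. Let $b\in\Z_{(p)}[\Sigma_p]$ be the central idempotent that belongs to the hooks. Then $(1-b)F$ is a sum of tensor products of a presheaf of vector spaces and a projective $\F_p[\Sigma_p]$-module, so $y$ is zero on it.

We claim that $\operatorname{Ext}^2(F,bF)=0$ in the category of presheaves of $\F_p[\Sigma_p]$-modules. The presheaf $F$ has the resolution
$$C_l=\bigoplus_{S\subset[p],\ |S|=p-1-l}\F_p[\Inj(-,S)]\otimes\det([p]\smallsetminus S),$$
whose value at $U$ is a sum of chain complexes of simplices. For $l\leqslant p-2$, the term $C_l$ is induced from a subgroup of order prime to $p$, and hence, is projective. For a subset $S$ of cardinality $p-3$,
$$\operatorname{Hom}(C_2,bF)=(bF(S)\otimes\operatorname{sgn})^{\Sigma_{p-3}\times\Sigma_3},$$
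where $\Sigma_{p-3}$ acts on both $S$ and $[p]$, and where $\operatorname{sgn}$ is the sign representation of $\Sigma_3$. Since the group has order prime to $p$, we may compute the dimension in characteristic zero. By Pieri's rule, $\mathbb{Q}[\Inj(S,[p])]$ is the sum of the $V_\lambda\otimes V_\mu$ for which $\lambda/\mu$ consists of three boxes in distinct columns. By the dual rule, such a summand contributes only if the three boxes also lie in distinct rows. A hook does not contain three such boxes. This proves the claim.

It follows that the transfer from $C_p$ to $\Sigma_p$ of the map $y\sigma\colon bF\to\Sigma^2bF$ is zero. We restrict back to $C_p$ and use the double coset formula. Since $y$ vanishes on the trivial subgroup, only the normalizer of $C_p$ contributes, and we find that
$$y\cdot\sum_{a\in\F_p^*}a^{-1}\sigma^a=0.$$
The polynomial $\sum a^{-1}\sigma^a$ has a simple zero at $\sigma=1$, so it is the product of $\sigma-1$ and a unit of $\F_p[C_p]$. Hence, $c$ is zero on $bF$, too.
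\end{proof}

The following result is an analog of the nilpotence on $GL_r$ of the universal class $e_1$ of Friedlander and Suslin~\cite{friedlandersuslin}.

\begin{proposition}\label{nilpotence}
If $P\in\mathcal{C}$ has a filtration with $r$ quotients, each of which is a shift of $\mathbf{1}$, then $c^r$ is zero on $P^{\otimes p}$.
\end{proposition}

\begin{proof}
We argue by induction on $r$, the case $r=0$ being trivial. Since $C_p$ acts trivially on $(\Sigma^m\F_p)^{\otimes p}$, we may shift $P$ and assume that there is a cofiber sequence $\mathbf{1}\to P\to P'$, where $P'$ has a filtration with $r-1$ quotients. By induction, the map $c^{r-1}$ on $P^{\otimes p}$ factors through $\Sigma^{2r-2}F$, and Lemma~\ref{fatwedge} shows that $c^r=0$.
\end{proof}

\begin{theorem}\label{vanishing}
Let $G$ be a local system of finite abelian groups of order prime to $p$ on a connected space $B$, and let $P$ be a family of $\Sp[G]$-modules over $B$ whose fiber can be built from at most $r$ cells. If $1\leqslant s\leqslant p-2-4r$, then the image of $\chi_s(P)$ in $\pi_{2s}\Gamma(B,J\wedge\Sp[G])$ is zero.
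\end{theorem}

\begin{proof}
We write $R=\Sp[G]$, and first show that $c^r$ is zero on $\F_p\wedge P^{\otimes p}$. This may be checked after extending scalars to a finite field $\F$ that contains the values of all characters of $G$. A family of $\F[G]$-modules over $B$ is the same as a family of complexes of $\F$-vector spaces over the finite covering of $B$ formed by these characters. On each component of this covering, the family that corresponds to $P$ has homology of total dimension at most $r$, and its monodromy group is finite. By a transfer argument, we may pass to the covering that corresponds to a $p$-Sylow subgroup of the monodromy group. There the monodromy is unipotent, so the Postnikov filtration refines to a filtration to which Prop.~\ref{nilpotence} applies.

Let $e\colon S^0\to S^{\C}$ be the inclusion. The map $e^r\wedge(\sigma-1)^r$ of families of $R$-modules over $B\times BC_p$ induces $c^r$ upon smashing with $\F_p$. Therefore, it lifts to a map
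$$P^{\otimes p}\to I\wedge S^{r\C}\wedge P^{\otimes p}.$$
Let $m=p-1-s$, so that $4r<m\leqslant p-2$. We compose four copies of this lifting with $\sigma(\sigma-1)^{m-4r}$ and take the trace. This shows that the composition
\begin{equation}\label{lifted}
BC_p^{-4r\C}\xrightarrow{\,e^{4r}\,}BC_{p+}\xrightarrow{\,\tr(\sigma(\sigma-1)^m)\,}\Gamma(B,R)
\end{equation}
lifts to $\Gamma(B,I^{\wedge4}\wedge R)$.

The Thom spectrum on the left is $(-8r)$-connective and $2s-1<2p-3-8r$, so its homotopy group in degree $2s-1$ is equal to its homology group $\Z/p\Z$. A generator extends to a map
$$\mu\colon\Sigma^{2s-1}\Sp/p\to BC_p^{-4r\C},$$
which is non-zero on $H_{2s}(-;\F_p)$. Let $\pi\colon\Sigma^{2s-1}\Sp/p\to S^{2s}$ be the pinch map. Maps from $\Sigma^{2s-1}\Sp/p$ to $B\T_+$ are determined by their effect on $H_{2s}(-;\F_p)$, so we may choose $\mu$ such that its image in $B\T_+$ is $\iota_s\circ\pi$. The automorphism $a^{-1}$ acts on $H_{2s}(BC_p;\F_p)$ by $a^{-s}=a^m$. Hence, by Lemma~\ref{fuller}, the composition of $\mu$ and~\eqref{lifted} is
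$$\sum_{l=0}^m(-1)^{m-l}\binom{m}{l}(l+1)^m\cdot\chi_s(P)\circ\pi=m!\cdot\chi_s(P)\circ\pi.$$
Since $m!$ is a unit, $\chi_s(P)\circ\pi$ lifts to $\Gamma(B,I^{\wedge4}\wedge R)$. This is adjoint to the statement of the theorem.
\end{proof}

\section{The cyclic matrix}\label{matrixsection}

Given an integer $i$ with $1\leqslant i\leqslant(p-3)/2$, we put
\begin{equation}\label{numbers}
k=2p-3,\qquad j=p-2+2i,\qquad n=pk+j,\qquad s=p-2-i.
\end{equation}
Then $j<2p-3$ and $n+1+2s=2p^2-5$. We let $C_p$ act on the unit sphere $S^j\subset\C^{(j+1)/2}$ by multiplication, and on $Y=(S^k)^p$ by cyclically permuting the coordinates $x_l$, $l\in\Z/p\Z$. Let
$$X=S^j\times_{C_p}Y,\qquad \bar X=S^j_+\wedge_{C_p}(S^k)^{\wedge p}.$$
The stable splitting $S^k_+\simeq S^0\vee S^k$ makes $(S^k)^{\wedge p}$ an equivariant stable summand of $Y_+$, and $\bar X$ a stable summand of $X_+$. The space $\bar X$ is the Thom space of an oriented bundle over the lens space $L=S^j/C_p$, and is the $n$-skeleton of the extended power $D(S^k)=((S^k)^{\wedge p})_{hC_p}$. The Hurewicz map gives an isomorphism $\deg\colon\pi_n(\Sigma^\infty\bar X)\to\Z_{(p)}$, and $\pi_n(D(S^k))$ is the quotient $\Z/p\Z$.

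Let $\alpha\colon S^k\to\Omega^\infty\Sp$ represent a generator of $\pi_k(\Sp)$, and let $P$ be the free $\Sp[t^{\pm1}]$-module on generators $e_l$, $l\in\Z/p\Z$, which are permuted by $C_p$. The formula
\begin{equation}\label{matrix}
\Phi(x)e_l=e_l+\alpha(x_l)\,t\,e_{l+1}
\end{equation}
defines an equivariant family of automorphisms of $P$ parametrized by $Y$. Since $P$ is induced from the trivial subgroup, such a family is determined up to homotopy by the non-equivariant homotopy class of the map $x\mapsto\Phi(x)e_0$. We obtain an automorphism of a family of modules over $X$, and hence, a map
$$[\Phi]\colon\Sigma X_+\to K(\Sp[t^{\pm1}]).$$
Matrices of this shape are familiar from the $K$-theory of a suspension~\cite{ccgh,ogle}. The purpose of this section is to prove the following result.

\begin{proposition}\label{traceofmatrix}
There is a unit $u\in\F_p^*$ such that, for all $\zeta\in\pi_n(\Sigma^\infty\bar X)$,
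$$\chi_s([\Phi](\zeta))=u\deg(\zeta)\,\alpha_1\beta_1t^p\in\pi_{2p^2-5}(\Sp[t^{\pm1}]).$$
\end{proposition}

We begin with a lemma. Its first step, the description of $\beta_1$ by an extended power, is classical; compare~\cite{toda}.

\begin{lemma}\label{betalemma}
The composition
$$\Sigma D(S^k)\xrightarrow{\,D(\alpha)\,}\Sigma BC_{p+}\to\Sigma B\T_+\xrightarrow{\,\operatorname{Nm}\,}F(B\T_+,\Sp)\xrightarrow{\,\iota_s^*\,}S^{-2s},$$
where $\operatorname{Nm}$ is the norm map, takes a generator of $\pi_{n+1}$ to a non-zero multiple of $\alpha_1\beta_1$.
\end{lemma}

\begin{proof}
Let $\vartheta\colon D(S^k)\to\Sp$ be the composition of $D(\alpha)$ and the collapse map. The stems $pk,\dots,pk+p-3$ are zero. Therefore, $\vartheta$ factors through the quotient by the $(pk+p-3)$-skeleton, and on the bottom cell of this quotient it is a multiple of $\beta_1$.

We show that this multiple is non-zero. Let $C$ be the mapping cone of $\alpha$ with bottom cohomology class $v$. In the cohomology of $D(C)$, we have $P^p(v^{\otimes p})=(P^1v)^{\otimes p}$, and this class is pulled back from a Thom class of $D(S^{k+1})$. There is a map from the mapping cone of $D(\alpha)$ to $D(C)$ that covers the canonical map $\Sigma D(S^k)\to D(S^{k+1})$. The latter multiplies the Thom class by the Euler class of the reduced regular representation, which is non-zero. Hence, $P^p$ is non-zero on the bottom class in the mapping cone of $\vartheta$. If the multiple of $\beta_1$ were zero, then on the $(pk+p-1)$-skeleton $\vartheta$ would factor through a map $S^{pk+p-1}\to\Sp$ detected by $P^p$. By the mod $p$ Hopf invariant one theorem, no such map exists.

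Next, $L$ maps to $\C P^{(j-1)/2}$, and the classes $\iota_l$ split $\C P^{(j-1)/2}_+$ stably as a sum of spheres. Let $y_l\colon L_+\to S^{2l}$ be the resulting cohomotopy classes. The component at $\iota_l$ of the map $\bar X\to B\T_+$ is the cup product $y_l\vartheta\colon\bar X\to S^{2l}$. Its value on $\zeta$ lies in the even stem $n-2l$, which is zero unless $l=i$. The classes $y_i$ and $\vartheta$ have filtration $2i$ and $p-2$ with respect to the skeleta of $L$, and the product of generators of $H^{2i}(L;\F_p)$ and $H^{p-2}(L;\F_p)$ generates $H^j(L;\F_p)$. Hence, $y_i\vartheta$ is the collapse onto the top cell followed by a non-zero multiple of $\beta_1$. So the generator maps to a non-zero multiple of $\iota_i\circ\beta_1$ in $B\T_+$.

Finally, the cofiber of the norm map $\Sigma B\T_+\to F(\C P^s_+,\Sp)$ is $\Sigma^2\C P^\infty_{-s-1}$; see~\cite[Sect.~16]{greenleesmay}. In its cohomology, $P^1(y^{-s-1})=-(s+1)y^i$ is non-zero. Therefore, $\iota_s^*\operatorname{Nm}(\iota_i)$ is a non-zero multiple of $\alpha_1$.
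\end{proof}

\begin{proof}[Proof of Prop.~\ref{traceofmatrix}]
Let $\Sp\{Q\}$ be the free associative ring spectrum on a spectrum $Q$. Word length gives the natural $\T$-equivariant decomposition
$$T(\Sp\{Q\})=\Sp\vee\bigvee_{w\geqslant1}Z_w(Q),\qquad Z_w(Q)=\T_+\wedge_{C_w}Q^{\wedge w}.$$
We take $Q=C_{p+}\wedge S^k$, whose summands we call the letters $z_l$. The family $\Phi$ is obtained from the equivariant family $\tilde\Phi(x)e_l=e_l+z_l(x_l)e_{l+1}$ by extension of scalars along the $C_p$-invariant ring maps
$$\Sp\{Q\}\to\Sp\{S^k\}\to\Sp\{S^0\}=\Sp[t]\to\Sp[t^{\pm1}],$$
where the first two are induced by the fold map and by $\alpha$. So the coefficient of $t^w$ in $\chi_s([\Phi](\zeta))$ is determined by the component in word length $w$ of the trace of $\tilde\Phi$.

This coefficient is zero for $w\leqslant0$. If $w>0$ is prime to $p$, then it factors through $Z_w(S^0)^{h\T}\simeq S^1$, and every map $S^1\to S^{-2s}$ is null. If $w\geqslant2p$, then it factors through $F(S(\C^{s+1})_+,Z_w(S^k))^{h\T}$, which is $(wk-2s)$-connective, and $wk-2s>n+1$. Only $w=p$ remains.

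The relevant component is a $C_p$-equivariant map
$$\psi\colon\Sigma(S^k)^{\wedge p}\to Z_p(Q)^{h\T},$$
where $C_p$ acts on the target by permuting the letters. The spectrum $Z_p(Q)$ is a sum indexed by the cyclic words of length $p$. A non-constant cyclic word contributes $\T_+\wedge S^{pk}$, whose homotopy fixed point spectrum is $S^{pk+1}$.

We first determine the underlying map of $\psi$. Row and column operations show that, non-equivariantly, $[\tilde\Phi]$ is the class of the unit $1\pm\omega$, where $\omega$ is the product of all the $z_l(x_l)$ in cyclic order. This is the image of the class of $1+z$ by a ring map $\Sp\{S^{pk}\}\to\Sp\{Q\}$, where $z$ is the generator. In word length one, the Dennis trace of $1+z$ has Hurewicz image $1\otimes z$, which generates $H_{pk+1}(\T_+\wedge S^{pk})$. It follows that the underlying map of $\psi$ is an equivalence onto the summand indexed by $\omega$ and is null on all other summands.

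The constant words are permuted freely, so the component of $\psi$ in their sum is equivariantly null. On the sum $Z'$ of the remaining summands, the norm map $\Sigma Z'_{h\T}\to Z'^{\,h\T}$ is an equivalence. Therefore, after passing to $C_p$-orbits and applying the fold map, we obtain a composition
$$\Sigma D(S^k)\to\Sigma Z'_{h(\T\times C_p)}\to\Sigma Z_p(S^k)_{h\T}=\Sigma D(S^k)\xrightarrow{\,\operatorname{Nm}\,}Z_p(S^k)^{h\T}.$$
The first map is induced by an equivariant map between sums of spheres of the same dimension, so its effect on homology depends only on the underlying map. It is thus an isomorphism onto the homology of the summand indexed by $\omega$. The second map is an equivalence on this summand. Indeed, the group $C_p\times C_p$ that rotates words and permutes letters acts transitively on the $p$ rotations of $\omega$, and the stabilizer projects isomorphically onto the rotation group.

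Hence, the composition is the norm map preceded by a self-equivalence of $\Sigma D(S^k)$. We now apply the map $Z_p(S^k)\to Z_p(S^0)\to\Sp$. Naturality of the norm map and Lemma~\ref{betalemma} complete the proof.
\end{proof}

\section{Parametrized torsion}\label{torsionsection}

For a space $Z$, let $\Wh(Z)$ be the cofiber of the assembly map $Z_+\wedge A(*)\to A(Z)$. If $G$ is an abelian group, then $A(BG)=K(\Sp[G])$, and the multiplication map $T(\Sp[G])\to\Sp[G]$ is induced by the map that takes a free loop in $BG$ to its class in $G$. The trace map is natural in spaces, and constant loops map to the identity element. Therefore, $\chi_s$ induces a map
$$\bar\chi_s\colon\Wh(BG)\to\Sigma^{-2s}\,\Sp[G]/\Sp,$$
which is natural in $G$.

A fibration $E\to B$ with homotopy finite fibers has an Euler characteristic, which is a section of the family of spectra $A(E_b)$. A map $E_b\to BG$ takes it to the class of the $\Sp[G]$-module $\Sigma^\infty_+\tilde E_b$, where $\tilde E_b$ is the induced covering. Dwyer, Weiss, and Williams~\cite[Sect.~8]{dww} prove that, for a bundle of compact topological manifolds, the induced section of $\Wh(E_b)$ has a preferred null-homotopy, compatible with base change.

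Let $f\colon E'\to E$ be a fiber homotopy equivalence between two such bundles over a finite complex $X$, and let $E\to Z$ be a map. The difference between the two null-homotopies defines the torsion
$$\tau(f)\colon\Sigma X_+\to\Wh(Z).$$
It is natural in $X$ and $Z$ and depends only on the fiber homotopy class of $f$. Steimle~\cite[Thm.~1.1 and Sects.~4--7]{steimle} proves the following properties.
\begin{enumerate}
\item[(i)] The torsion of a homeomorphism and of the inclusion $E\to E\times[0,1]$ is zero.
\item[(ii)] $\tau(f\circ g)=\tau(f)+\tau(g)$.
\item[(iii)] If both bundles are glued from two bundles along a common part of their boundaries, and if $f$ restricts to equivalences $f_1$ and $f_2$ of the pieces and $f_0$ of the common part, then $\tau(f)=\tau(f_1)+\tau(f_2)-\tau(f_0)$.
\end{enumerate}
If $f$ is a self-equivalence of $E$ over $Z=S^1$, then the two null-homotopies are the same, and their difference is the loop defined by $f$. With the appropriate sign convention, we thus have the following.
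\begin{enumerate}
\item[(iv)] In this case, $\tau(f)$ is the class of the automorphism of the family of $\Sp[t^{\pm1}]$-modules $\Sigma^\infty_+\tilde E_b$ induced by $f$.
\end{enumerate}

We need the parametrized form of the usual formula for the torsion of an $h$-cobordism. Let $E\to X$ be a bundle of compact $d$-manifolds with a map $E\to S^1$ that is an isomorphism on the fundamental group of each fiber, and let $X'\to X$ be a finite covering. Let $W$ be a bundle of $h$-cobordisms on $E$ of the form
$$V=E\times[0,1]\cup H_m,\qquad W=V\cup H_{m+1},\qquad H_l=X'\times D^l\times D^{d+1-l},$$
where $3\leqslant m\leqslant d-3$, and where the handles are attached fiberwise. Suppose given a fiberwise embedding of $X'\times D^d$ in $E$, along with continuous families of paths in the fibers of $V$ from the centers of these discs to the centers of the $m$-handles and to the base points of the attaching spheres of the $(m+1)$-handles. The discs define a family $P$ of free $\Sp[t^{\pm1}]$-modules. The paths identify the relative suspension spectra of the infinite cyclic coverings of $(V,E)$ and $(W,V)$ with $\Sigma^mP$ and $\Sigma^{m+1}P$, so the boundary map becomes an automorphism $\partial$ of $P$.

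\begin{lemma}\label{handles}
The torsion of the inclusion $E\to W$ is $(-1)^m[\partial]$.
\end{lemma}

\begin{proof}
All constructions are fiberwise. Let $W^0=V^0\cup H_{m+1}$ be obtained by attaching cancelling pairs of handles in the given discs, so that $W^0\cong E\times[0,1]$. Since $E\to W$ is an equivalence, the $m$-handles and the paths provide a homotopy in $E$ between the attaching maps of $H_m$ in $V^0$ and in $V$. Homotopy extension gives an equivalence $g\colon V^0\to V$ that is the identity on $H_m$ and is homotopic to the identity on $E\times[0,1]$. By~(iii), $\tau(g)=0$.

The bundle $V^0$ deformation retracts onto the union of $E$, the attaching region of $H_{m+1}$, and arcs that join the two. Hence, there is a map $f\colon V^0\to V^0$, equal to the identity on $E$, such that up to homotopy $gf$ takes the arcs to the given paths and the attaching map of $H_{m+1}$ in $W^0$ to that in $W$. The map $f$ induces $\Sigma^m\partial$ on $\Sigma^mP$. So it is an equivalence, and~(iv) shows that $\tau(f)=(-1)^m[\partial]$. After a homotopy, $gf$ extends by the identity on $H_{m+1}$ to an equivalence $W^0\to W$, whose restriction to $E$ is homotopic to the inclusion. The lemma follows from~(i)--(iii).
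\end{proof}

\section{The bundle of solid tori}\label{bundlesection}

Let $d\geqslant7$ and $N=\T\times D^{d-1}$, and let $C_p$ act on $N$ by rotation. We keep the notation~\eqref{numbers}.

\begin{theorem}\label{realization}
There is a sign $\varepsilon=\pm1$, independent of $i$, with the following property. For each $1\leqslant i\leqslant(p-3)/2$, there is a class $\theta\in\pi_n(B\Diff_\partial(N))$ and a fiber homotopy trivialization of the corresponding bundle, relative to the boundary, whose torsion $\tau\in\pi_{n+1}(\Wh(S^1))$ satisfies
$$\bar\chi_s(\tau)=u\,\alpha_1\beta_1\big(t^p+(-1)^i\varepsilon\,t^{-p}\big),\qquad u\in\F_p^*.$$
\end{theorem}

We first construct a $C_p$-equivariant bundle of $h$-cobordisms on $N$ over $Y$. As in Hatcher's construction of disc bundles, we vary the attaching map in a cancelling pair of handles.

We introduce a standard cancelling pair of handles of indices $3$ and $4$ in $(N/C_p)\times[0,1]$, and regard $S^3$ as the group of unit quaternions. In the middle level, the attaching sphere has a neighborhood $S^3\times\R^{d-3}$ that meets the belt sphere in $\{-1\}\times\R^{d-3}$. In this neighborhood and far from the attaching region, we choose a subset
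$$U=S^3\times D^3\times D^{d-6}$$
with coordinates $(g,v,z)$. Since $d\geqslant7$, we may consider the $4$-disc $\{1\}\times2D^3\times[0,2]$, whose boundary meets $U$ in $\{1\}\times D^3\times\{0\}$. We join the attaching sphere to this boundary by a tube along an arc that runs once around $N/C_p$ and avoids $U$, the interior of the disc, and the belt sphere. This changes the attaching map by an isotopy supported away from the belt sphere. We may arrange that the new attaching region meets $U$ in the set where $(g,z)$ lies in a small ball about $(1,0)$, and that $(g,z)$ is its normal coordinate there.

We lift this decomposition to $N\times[0,1]$. We obtain belt spheres $B_l$, attaching spheres $A_l$, and sets $U_l$, for $l\in\Z/p\Z$. The set $U_{l+1}$ meets only $B_{l+1}$ and $A_l$. Let
$$a_x\colon D^3\to S^3\qquad(x\in S^k=\R^k\cup\{\infty\})$$
be a smooth family of maps that represents $\alpha_1\in\pi_{2p}(S^3)$ and satisfies $a_x(v)=1$, if $|x|\geqslant1$ or if $v$ is near $\partial D^3$. Given $x\in Y$, we modify the attaching map of the $l$th $4$-handle by composing it, in $U_{l+1}$, with the diffeomorphism
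$$(g,v,z)\mapsto(a_{x_l}(v)g,v,z).$$
The modified maps are disjoint embeddings. Let $W_x$ be the resulting cobordism. These cobordisms form a smooth $C_p$-equivariant bundle over $Y$, trivialized near the bottom and the sides, whose fiber over the base point is $N\times[0,1]$.

\begin{lemma}\label{cancellation}
This bundle is equivariantly trivial, relative to the bottom and the sides, over the subspace $Y_0\subset Y$ where $|x_l|\geqslant1$ for some $l$.
\end{lemma}

\begin{proof}
Let $\xi$ be the standard gradient-like vector field of the handle decomposition. Its trajectories from the critical point of index $3$ numbered $l'$ to the critical point of index $4$ numbered $l$ correspond to the points of $B_{l'}\cap A_l$. For $l'=l$, there is exactly one. Its closure $\gamma_l$ has a neighborhood $\Omega_l$ on which everything is standard and independent of $x$, and we choose these neighborhoods disjoint. Other trajectories of this kind exist only if $l'=l+1$ and $|x_l|<1$.

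We claim that there are smaller neighborhoods $\Omega_l'$, independent of $x$, with the following property: a segment of a $\xi$-trajectory that starts in $\Omega'_{l'}$, leaves $\Omega_{l'}$, and ends in $\Omega'_l$ exists only if $l'=l+1$ and $|x_l|<1$. Otherwise, by compactness, there is a parameter $x$ that violates this condition and a possibly broken trajectory from $\gamma_{l'}$ to $\gamma_l$ that passes through the boundary of $\Omega_{l'}$. There are only two critical levels, so this gives an unbroken trajectory between the critical points which is not one of the $\gamma_l$. This is a contradiction.

By the proof of~\cite[Thm.~5.4]{milnor}, we can alter $\xi$ on a compact subset of each $\Omega'_l$ to obtain a nowhere zero vector field $\xi'$, all of whose trajectories leave $\Omega_l$ in both directions. We do so equivariantly and independently of $x$. After a $\xi'$-trajectory through $\Omega'_{l+1}$ has left $\Omega_{l+1}$, the next of the smaller neighborhoods that it meets can only be $\Omega'_l$, and only if $|x_l|<1$. For $x\in Y_0$, it therefore eventually avoids them all, agrees with a $\xi$-trajectory, and reaches the top. Similarly, it comes from the bottom. The flow of $\xi'$ is the desired trivialization.
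\end{proof}

The group $C_p$ moves the boundary of $N$. To correct this, we wind $N$ around itself $p$ times.

\begin{lemma}\label{braids}
There is a smooth family of embeddings $h_\nu\colon N\to\operatorname{int}N$, $\nu\in S^j$, that cover the $p$th power map of $\T$ and satisfy $h_{\sigma\nu}\circ\sigma=h_\nu$.
\end{lemma}

\begin{proof}
Let $\operatorname{Conf}$ be the space of injective maps $C_p\to\R^{d-1}$, which is simply connected. For $S\subset C_p$, forgetting the points outside $S$ and putting them back far away defines an idempotent on $\pi_l(\operatorname{Conf})$, and the product of two of these corresponds to the intersection. As in~\cite{cef}, they decompose $\pi_l(\operatorname{Conf})$ into summands indexed by the subsets of $C_p$. The summand for the empty set is zero. The summand for $C_p$ consists of the classes that vanish when any one point is forgotten. By the Fadell--Neuwirth fibration, these are the classes in $\pi_l(\bigvee^{p-1}S^{d-2})$ that vanish when any one sphere is collapsed, and by Hilton's theorem, they are zero for $l\leqslant(p-1)(d-3)$. The other summands are permuted freely.

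Hence, $H^{l+1}(C_p;\pi_l(\operatorname{Conf}))=0$ for $l\leqslant(p-1)(d-3)$, and $\operatorname{Conf}_{hC_p}\to BC_p$ has a section over the $(j+1)$-skeleton. The manifold $S^j\times_{C_p}\T$ has dimension $j+1$ and a free action by $C_p$ on the second factor, so it admits a smooth equivariant map to $\operatorname{Conf}$. Equivalently, it admits a smooth map $f$ to $\R^{d-1}$ that is injective on each orbit. After scaling $f$, the formula $h_\nu(z,w)=(z^p,f[\nu,z]+\delta w)$ with $\delta>0$ small defines the required embeddings.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{realization}]
We insert $W_x$ into $N\times[0,1]$ along $h_\nu$. This gives a bundle $W$ of $h$-cobordisms on $N$ over $X$, and by Lemma~\ref{cancellation}, it is pulled back from a bundle over $\bar X$. Let $E$ be its top boundary, and let $f\colon E\to X\times N$ be the composition of the inclusion in $W$ and a retraction onto the bottom, chosen to be the projection near the sides. The pair $(E,f)$ is pulled back from $\bar X$, too. By Freudenthal's theorem, there is a map $\zeta\colon S^n\to\bar X$ of degree prime to $p$, and we define $\theta$ by pulling back along it. By naturality, $\tau$ is the value of $\tau(f)$ on the stable class of $\zeta$ in the summand $\bar X$ of $X_+$.

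We apply Lemma~\ref{handles} to $W$ twice: from the bottom with $m=3$, and from the top with $m=d-3$. We take $p$ discs near the boundary of $h_\nu(N)$, permuted by $C_p$, and use paths in the middle level to the points $B_l\cap A_l$. Writing $\partial$ and $\partial'$ for the two boundary maps, we obtain
$$\tau(f)=[\partial]+(-1)^{d-3}[\partial'].$$

The entries of $\partial$ are the collapse maps from the spheres $A_l$ to the normal discs of the spheres $B_{l'}$, and vice versa for $\partial'$. We orient the handles such that the diagonal entries are $1$. The only other entries come from the sets $U_{l+1}$, where the collapse maps are induced by
$$v\mapsto a_{x_l}(v)\qquad\text{and}\qquad(v,z)\mapsto(-a_{x_l}(v)^{-1},z),$$
respectively. Both families represent $\pm\alpha_1$ stably. Moreover, $h_\nu$ takes the arc from the $l$th pair of handles to the $(l+1)$th pair once around $N$. Hence, for a suitable choice of the generator $\alpha$, we have $\partial=\Phi$ and
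$$\partial'(x)e_{l+1}=e_{l+1}+\alpha(\varrho x_l)\,t^{-1}e_l,$$
where $\varrho\colon S^k\to S^k$ is the identity or a reflection and does not depend on $i$.

We renumber the basis by $l\mapsto-l$. Then $\partial'$ is obtained from $\Phi$ by substituting $t^{-1}$ for $t$ and pulling back along the self-map of $X$ given by
$$[\nu,(x_l)]\mapsto[\bar\nu,(\varrho x_{-l-1})].$$
This map preserves the summand $\bar X$. Complex conjugation on $S^j$ has degree $(-1)^{(p-1)/2+i}$, and the permutation of the odd dimensional spheres has degree $(-1)^{(p-1)/2}$. So the map has degree $(-1)^i\deg\varrho$. The theorem now follows from Prop.~\ref{traceofmatrix}, with $\varepsilon=(-1)^{d-3}\deg\varrho$.
\end{proof}

\section{The homology of $B\Homeo(M)$}\label{finalsection}

Let $M$ be as in Thm.~\ref{main}, and let $\pi=\pi_1(M)$. We choose a characteristic subgroup $\pi'\subset\pi$ of finite index $e$ such that the covering $M'$ is orientable and the group $H=H_1(M';\Z)/\text{torsion}$ is non-zero. Let $r$ be the number of cells in a finite complex homotopy equivalent to $M'$, and let $p$ be a prime number with $p\geqslant8r+5$ and $p>e$. We choose $i\in\{4r,4r+1\}$ such that $(-1)^i\varepsilon=1$. Then $i\leqslant(p-3)/2$ and $1\leqslant s\leqslant p-2-4r$, so both Thm.~\ref{vanishing} and Thm.~\ref{realization} apply.

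Let $\gamma\in\pi'$ be an element whose image in $H$ is primitive. For every $w\geqslant1$, the loop $\gamma^w$ preserves orientation, so it is the core of an embedding of $N$ in the interior of $M$. Extending $\theta$ by the product bundle, we obtain a class
$$\theta_w\in\pi_n(B\Homeo_\partial(M))$$
together with a fiber homotopy trivialization. If $M$ is smooth, then $\theta_w$ lifts to $B\Diff_\partial(M)$.

\begin{theorem}\label{characteristic}
For every positive integer $m$ prime to $p$, there is a map of spectra
$$\kappa_m\colon\Sigma^\infty B\Homeo(M)_+\to\Sigma^{-2s-1}J$$
such that, with $u$ the unit from Thm.~\ref{realization},
$$\kappa_m(\theta_w)=\begin{cases}2eu\,\alpha_1\beta_1&(m\nmid w)\\0&(m\mid w).\end{cases}$$
\end{theorem}

\begin{proof}
The kernel $\pi''$ of the map $\pi'\to H/mH$ is a characteristic subgroup of $\pi$. Let $M''$ be the corresponding covering, and let $B_0$ be the classifying space of the group of homeomorphisms of $M''$ that cover a homeomorphism of $M$. The fiber of $B_0\to B\Homeo(M)$ is the classifying space of $\pi/\pi''$, which has order prime to $p$. So this map is an isomorphism on $\pi_n$ and a $p$-local stable equivalence, and it suffices to define $\kappa_m$ on $B_0$.

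Over $B_0$, we have a fiberwise covering $E''\to E'$ of bundles with fibers $M''$ and $M'$. Its groups of deck transformations form a local system $G$ with fiber $H/mH$, and $P_b=\Sigma^\infty_+E''_b$ is a family of $\Sp[G]$-modules with $r$ cells. Let $B$ be obtained from $B_0$ by attaching an $(n+1)$-cell along each $\theta_w$. The fiber homotopy trivializations extend $E''\to E'$, as a map of fibrations, over $B$, and hence, they extend $P$.

Let $\epsilon\colon\Sp[G]/\Sp\to\Sp$ be the sum of the coefficients of the non-trivial group elements. It is invariant under automorphisms of $G$, so we obtain a map
$$\epsilon\bar\chi_s(P)\colon\Sigma^\infty B_+\to S^{-2s}.$$
Since $E'$ is a manifold bundle over $B_0$, the restriction of this map to $B_0$ has a preferred null-homotopy. This gives a map from $B/B_0=\bigvee_wS^{n+1}$ to $S^{-2s}$. By the definition of torsion, its value on the $w$th sphere is $\epsilon\bar\chi_s(\tau_w)$, where $\tau_w$ is the torsion of the fiber homotopy trivialization of $\theta_w^*E'$.

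The solid torus with core $\gamma^w$ lifts to $e$ disjoint solid tori in $M'$, and the class in $H$ of each of their cores is $w$ times a primitive element. By additivity, $\tau_w$ is the sum of the $e$ corresponding images of $\tau$. Each of the $2e$ images of $t^{\pm p}$ in $H/mH$ is trivial if and only if $m$ divides $w$. Thm.~\ref{realization} now shows that $\epsilon\bar\chi_s(\tau_w)$ has the value in the statement.

Finally, by Thm.~\ref{vanishing}, the composition
$$\Sigma^\infty B_+\to\Sigma^\infty B/B_0\to S^{-2s}\to\Sigma^{-2s}J$$
is null. Therefore, the map $\Sigma^\infty B/B_0\to\Sigma^{-2s}J$ factors through the boundary map to $\Sigma\Sigma^\infty B_{0+}$, whose restriction to the $w$th sphere is the suspension of $\theta_w$. The desuspension of such a factorization is the required map $\kappa_m$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]
Let $\mathcal{M}$ be one of the moduli spaces in the statement. The classes $\theta_w$ are defined in $\pi_n(\mathcal{M})$, and $\mathcal{M}$ maps to $B\Homeo(M)$. By Thm.~\ref{characteristic} and Lemma~\ref{survives}, the element $\kappa_{2^a}(\theta_{2^b})$ of the $\F_p$-vector space $\pi_{2p^2-5}(J)$ is non-zero if and only if $b<a$. Hence, the classes $\theta_1,\theta_2,\theta_4,\dots$ are linearly independent in $\pi_n(\Sigma^\infty\mathcal{M}_+)\otimes\F_p$, and the group $\pi_n(\mathcal{M}_+\wedge\Sp/p)$ is infinite. The homotopy groups of $\Sp/p$ are finite $\F_p$-vector spaces. So the Atiyah--Hirzebruch spectral sequence shows that $H_q(\mathcal{M};\F_p)$ is infinite for some $q\leqslant n$, and $n<2p^2$.
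\end{proof}

\begin{thebibliography}{99}

\bibitem{agol} I. Agol, \emph{The virtual Haken conjecture}, Doc. Math. \textbf{18} (2013).

\bibitem{bismutlott} J.-M. Bismut and J. Lott, \emph{Flat vector bundles, direct images and higher real analytic torsion}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem{bhm} M. B\"okstedt, W.-C. Hsiang, and I. Madsen, \emph{The cyclotomic trace and algebraic $K$-theory of spaces}, Invent. Math. \textbf{111} (1993).

\bibitem{budneygabai} R. Budney and D. Gabai, \emph{Knotted $3$-balls in $S^4$}, arXiv:1912.09029.

\bibitem{bkk} M. Bustamante, M. Krannich, and A. Kupers, \emph{Finiteness properties of automorphism spaces of manifolds with finite fundamental group}, arXiv:2103.13468.

\bibitem{brw} M. Bustamante and O. Randal-Williams, \emph{On automorphisms of high-dimensional solid tori}, arXiv:2010.10887.

\bibitem{ccgh} G. Carlsson, R. Cohen, T. Goodwillie, and W.-C. Hsiang, \emph{The free loop space and the algebraic $K$-theory of spaces}, $K$-Theory \textbf{1} (1987).

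\bibitem{cef} T. Church, J. Ellenberg, and B. Farb, \emph{FI-modules and stability for representations of symmetric groups}, Duke Math. J. \textbf{164} (2015).

\bibitem{dww} W. Dwyer, M. Weiss, and B. Williams, \emph{A parametrized index theorem for the algebraic $K$-theory Euler class}, Acta Math. \textbf{190} (2003).

\bibitem{farrelljones} F. T. Farrell and L. E. Jones, \emph{Rigidity in geometry and topology}, Proceedings of the International Congress of Mathematicians (Kyoto, 1990).

\bibitem{friedlandersuslin} E. Friedlander and A. Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. \textbf{127} (1997).

\bibitem{friedrich} N. Friedrich, \emph{Homological stability of automorphism groups of quadratic modules and manifolds}, Doc. Math. \textbf{22} (2017).

\bibitem{grw} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. \textbf{186} (2017).

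\bibitem{greenleesmay} J. P. C. Greenlees and J. P. May, \emph{Generalized Tate cohomology}, Mem. Amer. Math. Soc. \textbf{113} (1995).

\bibitem{gkm} J. Grunewald, J. R. Klein, and T. Macko, \emph{Operations on $A$-theoretic nil-terms}, arXiv:math/0702580.

\bibitem{hatcher} A. Hatcher, \emph{Concordance spaces, higher simple-homotopy theory, and applications}, Proc. Sympos. Pure Math. \textbf{32} (1978).

\bibitem{hesselholt} L. Hesselholt, \emph{On the Whitehead spectrum of the circle}, arXiv:0710.2823.

\bibitem{hsiangsharpe} W.-C. Hsiang and R. W. Sharpe, \emph{Parametrized surgery and isotopy}, Pacific J. Math. \textbf{67} (1976).

\bibitem{kupers} A. Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. \textbf{23} (2019).

\bibitem{lfme} J. Lobo Fernandes and S. Mu\~noz-Ech\'aniz, \emph{Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range}, arXiv:2602.08140.

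\bibitem{malkiewichponto} C. Malkiewich and K. Ponto, \emph{Periodic points and topological restriction homology}, Int. Math. Res. Not. (2022).

\bibitem{mcduff} D. McDuff, \emph{The homology of some groups of diffeomorphisms}, Comment. Math. Helv. \textbf{55} (1980).

\bibitem{milnor} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

\bibitem{ogle} C. Ogle, \emph{On the homotopy type of $A(\Sigma X)$}, J. Pure Appl. Algebra \textbf{217} (2013).

\bibitem{ravenel} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, second ed., AMS Chelsea, 2004.

\bibitem{steimle} W. Steimle, \emph{Higher Whitehead torsion and the geometric assembly map}, J. Topol. \textbf{5} (2012), arXiv:1105.2116.

\bibitem{toda} H. Toda, \emph{Extended $p$-th powers of complexes and applications to homotopy theory}, Proc. Japan Acad. \textbf{44} (1968).

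\end{thebibliography}

\end{document}
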